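# The longest tour problem in the Euclidean plane is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finding a longest tour through $n$ points in the Euclidean plane is strongly NP-hard, as Fekete conjectured in 1999. Hardness extends to every $\ell_p$ norm with $1<p<\infty$ and to every non-polyhedral semialgebraic norm. We also give three algorithms: a fixed-parameter algorithm for polyhedral norms, a linear-time approximation scheme in fixed dimension, and an exact $n^{O(\sqrt n)}$-time algorithm in the plane.

## 1. Introduction

In the *Maximum Traveling Salesman Problem* (Max TSP) we are given $n$ points in a normed space and seek a Hamiltonian cycle of maximum total length.

### Previous results

**Complexity.** Barvinok, Fekete, Johnson, Tamir, Woeginger and Woodroofe [4] solve Max TSP in time $O(n^{f-2}\log n)$ when the unit ball is a fixed polytope with $f$ facets. Fekete [9, 4] proved NP-hardness for Euclidean distances in $\mathbb R^d$, $d\ge3$. He conjectured that the planar case is also NP-hard [6]. This is Problem 49 of The Open Problems Project [7], and to our knowledge it has remained open.

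**Approximation.** Serdyukov [15] and Barvinok [3] gave approximation schemes in fixed dimension. Serdyukov's cubic-time algorithm has relative error $O(n^{-2/(d+1)})$. Solving small instances exactly turns it into a $(1-\varepsilon)$-approximation in time $O(n^3)+2^{O(\varepsilon^{-(d+1)/2})}$. Shenmaier [16] gave an efficient scheme for doubling metrics.

**Exact algorithms.** We know of no exact algorithm for arbitrary planar Euclidean instances whose worst-case bound benefits from the geometry. The classical general bound is $O(2^nn^2)$. Even for unweighted Hamiltonicity, the recent subexponential bound of [8] has the form $2^{n^{1-o(1)}}$.

### New results

**Theorem 1.** Given $n$ distinct points of $\mathbb Z^2$ with coordinates $O(n^5)$ and an integer $L$, it is NP-hard to decide whether some tour has Euclidean length at least $L$. For an absolute constant $c>0$, it is also NP-hard to find a tour within a factor $1-cn^{-5}$ of the optimum. Hence there is no FPTAS unless P = NP.

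**Theorem 2.** Fix $d\ge2$ and a norm on $\mathbb R^d$ that is either $\ell_p$ with $1<p<\infty$, or semialgebraic and not polyhedral. It is NP-hard to find a tour within a factor $1-n^{-14}$ of the optimum, even for integer coordinates $O(n^6)$.

Together with [4], this classifies all fixed semialgebraic norms. Polyhedral norms need polynomially many arithmetic operations, and all others are NP-hard.

The next two theorems give deterministic algorithms. Theorems 3(b) and 4 use the real RAM with square roots, and 3(b) also rounds coordinates to a grid.

**Theorem 3.**

(a) Let the norm $\|x\|=\max_{1\le t\le k}|\langle a_t,x\rangle|$ and the dimension be part of the rational input. Then Max TSP can be solved in time $k^{O(k)}$ times a fixed polynomial in the input length.

(b) For fixed $d\ge 2$ and $0<\varepsilon\le 1/2$, Euclidean Max TSP in $\mathbb R^d$ has a $(1-\varepsilon)$-approximation in time $O(n)+2^{O(\varepsilon^{-(d-1)/2}\log(1/\varepsilon))}$.

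**Theorem 4.** A longest Euclidean tour of $n$ points in the plane can be found in time $n^{O(\sqrt n)}$.

### Method and credit

Our approximation scheme adapts the method of Kozma and Mömke [13] for a different objective, maximizing the shortest edge of a tour. They normalize a tour by edge exchanges and collapse clusters of points to vertices with multiplicities. They then find a *many-visits* tour of the clusters and expand each cluster in arbitrary order.

Our hardness construction can be described in similar terms. Our clusters lie on short radial segments. At the coarse scale only the many-visits tour matters, and it is forced to walk along a path of clusters. The order of expansion contributes a much smaller term, and we make that term enforce a walk along a second path. A walk in the square grid is exactly a pair of simultaneous walks along two paths.

Theorem 3(b) carries their clustering scheme directly over to the sum objective, and Theorem 4 also uses edge exchanges.

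We also borrow the following ideas.

- Reducing from grid graphs, with the two colour classes nearly antipodal, is Fekete's idea [9]. He uses the two angular coordinates of a sphere. In the plane we replace the missing angle by the radius.
- The tunnel formulation in Section 5 is from [4]. Guessing a connected skeleton and completing it optimally appears in [5, 4].
- Section 6 follows the separator approach to the minimum TSP [11]. Related spherical drawings are used for pairwise intersecting circles in [1].

## 2. Preliminaries for the reductions

A *grid graph* is a finite induced subgraph of the square lattice. Deciding whether a grid graph has a Hamiltonian cycle is NP-complete [12]. Let $G$ be a grid graph. We may assume that it is connected and has $n\ge4$ vertices.

Give the vertex $(x,y)$ the new coordinates $u=x+y$ and $v=x-y$. After shifting each by an even integer, we have $0\le u,v\le n$. Since $u\equiv v\pmod 2$, we can call a vertex *even* or *odd* according to this parity. Adjacency becomes

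$$
(u,v)\sim(u',w)\iff |u-u'|=1\ \text{ and }\ |v-w|=1. \tag{1}
$$

Throughout Sections 2–4, let $\delta=1/(10n)$.

We will assign to each vertex $z$ a point $p_z$ and a real number $y_z$. Define the *slack* of a pair by

$$
\operatorname{sl}(z,z')=y_z+y_{z'}-\|p_z-p_{z'}\|.
$$

Put $Y=2\sum_z y_z$. Every point has degree two in a tour $T$, so

$$
\operatorname{length}(T)=Y-\sum_{zz'\in T}\operatorname{sl}(z,z'). \tag{2}
$$

Thus the edges of $G$ need not be the longest pairs. They only need to have the smallest slack. The numbers $y_z$ come from the following quantitative form of the staircase property of Monge arrays.

**Lemma 5.** Let $F$ be a $C^2$ function on $[0,n]^2$ that is $\delta$-Lipschitz in each variable and satisfies $\partial^2F/\partial v\,\partial w\ge\kappa>0$. Set $h_0=h_1=F(0,1)/2$. For even $v$ and odd $w$, write

$$
S(v,w)=h_v+h_w-F(v,w),
$$

and define $h_2,\dots,h_n$ successively by requiring $S(v,w)=0$ whenever $|v-w|=1$. Then $|h_j-h_0|\le0.1$ for all $j$, and $S(v,w)\ge4\kappa$ whenever $|v-w|\ge3$.

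*Proof.* Subtracting two consecutive defining equations gives $|h_{j+2}-h_j|\le2\delta$. Hence $|h_j-h_0|\le j\delta\le0.1$.

For even $v<v'$ and odd $w<w'$, integrating the mixed derivative gives

$$
\begin{aligned}
&S(v,w')+S(v',w)-S(v,w)-S(v',w')\\
&\qquad=F(v,w)+F(v',w')-F(v,w')-F(v',w)\ \ge\ 4\kappa .
\end{aligned}
$$

If $w\ge v+3$, apply this to the even indices $v<w-1$ and the odd indices $w-2<w$. Two terms vanish, leaving $S(v,w)\ge S(v,w-2)+4\kappa$.

If $v\ge w+3$, apply it to $v-2<v$ and $w<v-1$. This gives $S(v,w)\ge S(v-2,w)+4\kappa$. Induction on $|v-w|$ finishes the proof. ∎

## 3. The Euclidean plane: proof of Theorem 1

Map the vertex $z=(u,v)$ to

$$
p_z=\big((-1)^u+\delta v\big)\,\big(\cos(\delta u),\ \sin(\delta u)\big).
$$

Consider an even vertex $z=(u,v)$ and an odd vertex $z'=(u',w)$. Their points lie on nearly opposite rays, at radii

$$
r=1+\delta v\in[1,1.1],\qquad s=1-\delta w\in[0.9,1]. \tag{3}
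$$

With $\theta=\delta|u-u'|\in[\delta,0.1]$, their distance is

$$
D_\theta(r,s)=\sqrt{r^2+s^2+2rs\cos\theta}\ \le\ 2.1 .
$$

Differentiating gives

$$
\frac{\partial^2D_\theta}{\partial r\,\partial s}
=\frac{\cos\theta}{D_\theta}-\frac{(r+s\cos\theta)(s+r\cos\theta)}{D_\theta^3}
=-\frac{rs\sin^2\theta}{D_\theta^3}.
$$

Let $F(v,w)=D_\delta(1+\delta v,\,1-\delta w)$. By the triangle inequality, $F$ is $\delta$-Lipschitz in each variable. Moreover,

$$
\frac{\partial^2F}{\partial v\,\partial w}=\frac{\delta^2rs\sin^2\delta}{D_\delta^3}
\ge\frac{0.9\cdot0.99}{2.1^3}\,\delta^4\ge\frac{\delta^4}{12}.
$$

Take the numbers $h_j$ from Lemma 5, and set $y_{(u,v)}=h_v$ and $\gamma=\delta^4/3$. Since $1.8\le F(0,1)\le2$, every $h_j$ lies in $[0.8,1.1]$.

**Lemma 6.** Every edge of $G$ has slack $0$. Every other pair has slack at least $\gamma$.

*Proof.* There are three cases.

*Equal parity.* The radii differ by at most $0.1$, and so do the polar angles. The distance is therefore at most $0.1+1.1\cdot0.1=0.21$. The slack is at least $1.6-0.21>\gamma$.

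*Opposite parity and $|u-u'|=1$.* The slack equals $S(v,w)$. By Lemma 5, it is $0$ if $|v-w|=1$ and at least $\gamma$ otherwise. By (1), the first alternative describes exactly the edges of $G$.

*Opposite parity and $|u-u'|\ge3$.* The slack equals $S(v,w)+D_\delta(r,s)-D_\theta(r,s)$, where $3\delta\le\theta\le0.1$. We have $S(v,w)\ge0$ and

$$
D_\delta-D_\theta=\frac{2rs(\cos\delta-\cos\theta)}{D_\delta+D_\theta}
\ge\frac37(\cos\delta-\cos3\delta)=\frac{12}{7}\sin^2\delta\cos\delta\ge\delta^2\ge\gamma. \qquad ∎
$$

By (2), every Hamiltonian cycle of $G$ has length exactly $Y$, and every other tour has length at most $Y-\gamma$.

**Integer coordinates.** Let $M=20n/\gamma=6\cdot10^5n^5$. Replace each coordinate of $Mp_z$ by an integer within distance $1$. The points $p_z$ are at least $\delta$ apart, so the new points are distinct. Rounding changes the length of any tour by at most $2\sqrt2\,n<3n$. Consequently:

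- every Hamiltonian cycle of $G$ has length at least $MY-3n$;
- every other tour has length at most $MY-17n$.

Choose an integer $L$ within $n$ of $MY-10n$. A tour of length at least $L$ exists if and only if $G$ is Hamiltonian.

Each $h_j$ is a sum of $O(n)$ values of $F$ with coefficients of absolute value at most $1$. Thus the points and $L$ can be computed by evaluating sines, cosines and square roots to $O(\log n)$ bits. This takes polynomial time and involves no exact comparison of sums of square roots.

**Approximation.** Since $Y\le2.2n$, the optimum is at most $MY+3n\le3nM$. If $G$ is Hamiltonian, a $(1-1/M)$-approximate tour therefore has length at least $MY-6n$. Such a tour must be a Hamiltonian cycle of $G$. This proves Theorem 1. ∎

## 4. Other norms: proof of Theorem 2

The reduction needs only one curved arc of the unit sphere.

**Lemma 7.** For each norm in Theorem 2, there are linearly independent $a,b\in\mathbb Z^d$ such that $g(t)=\|a+tb\|$ is $C^3$ near $0$ and $g''(0)>0$.

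*Proof.* For $\ell_p$, take $a=e_1+e_2$ and $b=e_2$. Then $g''(0)=(p-1)2^{1/p-2}>0$.

For a semialgebraic norm, smooth cell decomposition [10, Ch. 7] gives finitely many connected open sets, with dense union, on each of which the norm is $C^3$. Suppose the Hessian vanishes on all of them. On each set the norm then agrees with an affine function, which by convexity is a global lower bound for the norm. By continuity, the norm is the maximum of these finitely many functions. It is therefore polyhedral, a contradiction.

So the Hessian is nonzero on an open set, and hence at a rational point $a\ne0$. Being positive semidefinite, it has a positive diagonal entry there. Let $b$ be the corresponding coordinate vector, and multiply $a$ and $b$ by a common denominator. They are independent, since otherwise $g$ would be affine near $0$. ∎

Implied constants now depend on the norm. We may assume that $n$ exceeds any such constant. Put $c=g''(0)/2$ and $\tau=n^{-5}$, and map $z=(u,v)$ to

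$$
p_z=\big((-1)^u+\delta v\big)(a+\tau u\,b).
$$

Take an even vertex $z=(u,v)$ and an odd vertex $z'=(u',w)$. Define $r,s$ by (3), and let

$$
t=\tau u,\qquad t'=\tau u',\qquad H=\frac{rs}{r+s}\in[0.47,\,0.53].
$$

By the error formula for linear interpolation, there is a $\xi$ between $t$ and $t'$ with

$$
\begin{aligned}
\|p_z\|+\|p_{z'}\|-\|p_z-p_{z'}\|
&=rg(t)+sg(t')-(r+s)\,g\Big(\frac{rt+st'}{r+s}\Big)\\
&=\tfrac12H\,(t-t')^2g''(\xi)\\
&=c\tau^2H\,(u-u')^2\big(1+O(n^{-4})\big).
\end{aligned}\tag{4}
$$

Regard $F=-H$ as a function of $(v,w)$. It is $\delta$-Lipschitz in each variable, and

$$
\frac{\partial^2F}{\partial v\,\partial w}=\frac{2\delta^2rs}{(r+s)^3}\ge\frac{\delta^2}{6}.
$$

Lemma 5 gives numbers $h_j$ with $|h_j|\le1$. Set $y_z=\|p_z\|+c\tau^2h_v$. By (4),

$$
\frac{\operatorname{sl}(z,z')}{c\tau^2}=S(v,w)+H\Big((u-u')^2\big(1+O(n^{-4})\big)-1\Big).
$$

This quantity has absolute value $O(n^{-4})$ on edges of $G$. On non-edges with $|u-u'|=1$ it is at least $\frac23\delta^2-O(n^{-4})\ge\delta^2/2$. When $|u-u'|\ge3$ it is at least $1$.

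For two vertices of equal parity, the distance is at most $0.1\|a\|+o(1)$, while $y_z+y_{z'}\ge1.8\|a\|-o(1)$. Their slack is therefore at least a positive constant.

Thus a Hamiltonian cycle of $G$ has total slack $O(\tau^2n^{-3})$. Any other tour has total slack at least $c\tau^2(\delta^2/2-O(n^{-3}))$. By (2), each Hamiltonian cycle is longer than each of these other tours by $\Omega(n^{-12})$. All tours have length $O(n)$, so a $(1-n^{-14})$-approximation finds a Hamiltonian cycle whenever one exists.

Multiplying the points by $10n^6$ makes them integral. They are distinct because $a$ and $b$ are independent. ∎

## 5. Many-visits tours: proof of Theorem 3

We prove a stronger form of part (a) that allows multiplicities.

**Proposition 8.** Let $\|x\|=\max_{t\le k}|\langle a_t,x\rangle|$. Suppose $n$ cities are given as a list of locations with multiplicities in binary, and let $I$ be the total input length. A longest tour can be output in time $k^{O(k)}I^{O(1)}+O(n)$.

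### Tunnels

Call the indices $1,\dots,k$ *tunnels* and the vectors $\pm e_1,\dots,\pm e_k\in\mathbb Z^k$ *ports*. The ports $\pm e_t$ belong to tunnel $t$. Each city has two *slots*, and an *assignment* $\varphi$ maps slots to ports.

A slot of city $p$ assigned to $\pm e_t$ has weight $\pm\langle a_t,p\rangle$. The weight of $\varphi$ is the sum over all slots. The *type* of a city is its ordered pair of ports, and $W(p,\alpha)$ denotes the weight of city $p$ when it has type $\alpha$.

Let $\Gamma_\varphi$ be the multigraph on the used tunnels in which each city is an edge joining the tunnels of its two slots. Call $\varphi$ *balanced* if $\sum_s\varphi(s)=0$. Call it *feasible* if it is balanced and $\Gamma_\varphi$ is connected.

**Lemma 9** ([4]). Every tour yields a feasible assignment whose weight equals the tour's length. Conversely, a feasible assignment yields, in time $O(n+k)$, a tour whose length is at least the assignment's weight.

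*Proof.* Given a tour, assign to the two ends of each edge the opposite ports that realize its length.

Conversely, pair the $e_t$-slots arbitrarily with the $-e_t$-slots, for each $t$. These pairs are the edges of disjoint cycles covering the cities, with loops and 2-cycles allowed. If several cycles each have a pair at tunnel $t$, cyclically permuting the $-e_t$-slots of these pairs merges the cycles.

The incidence graph between cycles and used tunnels is connected. Take a spanning tree of it, and at each tunnel merge the cycles containing its tree neighbours. One cycle remains. Each of its edges $pq$ carries weight $\pm\langle a_t,p-q\rangle\le\|p-q\|$. ∎

### Completing a partial assignment

Fix a set $U$ of tunnels and the types of fewer than $k$ cities. In time $I^{O(1)}$ we can find a heaviest balanced extension using only tunnels in $U$, or report that none exists.

To do so, let $x_{i,\pi}\ge0$ count the free slots at location $i$ assigned to port $\pi$. There is one equation per location and one balance equation per tunnel. Each column of this system has two nonzero entries, both $\pm1$. By the Edmonds–Johnson theorem on bidirected graphs, integer programs whose columns have absolute sum at most $2$ are solvable in polynomial time [14, Ch. 36]. We store assignments as counts of cities by location and type.

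### Few cities suffice for connectivity

For a nonempty set $U$, let $\varphi$ be a heaviest balanced assignment using only tunnels in $U$. For each pair of types $(\alpha,\beta)$, consider the cities of $\varphi$-type $\alpha$. *Mark* the $4k^2$ of them with the largest values of $W(p,\beta)-W(p,\alpha)$, or all of them if there are fewer. At most $64k^6$ cities are marked.

**Lemma 10.** Suppose a heaviest feasible assignment uses exactly the tunnels in $U$. Then there is such an assignment $\psi$ for which $\Gamma_\psi$ has a spanning tree consisting of marked cities.

*Proof.* The case $|U|=1$ is trivial. Otherwise, choose such a $\psi$ that differs from $\varphi$ in the fewest slots, and fix a spanning tree of $\Gamma_\psi$.

To each slot $s$ where the assignments differ, associate the two terms $\psi(s)$ and $-\varphi(s)$. All these terms sum to zero, so they can be grouped into opposite pairs. Following slots and pairs alternately splits the slots into cyclic sequences. In each sequence, the $i$-th slot has terms $-\pi_i$ and $\pi_{i+1}$ for some ports $\pi_i$. A sequence with a repeated port splits into two shorter ones. Hence the differing slots can be partitioned into groups $Z$ with

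$$
|Z|\le2k,\qquad \sum_{s\in Z}\psi(s)=\sum_{s\in Z}\varphi(s).
$$

Exchanging the values of $\varphi$ and $\psi$ on a group keeps both assignments balanced. The exchange cannot make $\varphi$ heavier, so it cannot make $\psi$ lighter. If the group contained no slot of a tree city, $\psi$ would remain feasible and still use exactly $U$. This would contradict the choice of $\psi$. So there are at most $2(k-1)$ groups.

Call a city *special* if it lies in the tree or if its types under $\varphi$ and $\psi$ differ. There are at most $(k-1)+4k(k-1)<4k^2$ special cities.

Suppose a tree city $p$ is unmarked, with type $\alpha$ under $\varphi$ and $\beta$ under $\psi$. Then $4k^2$ cities were marked for $(\alpha,\beta)$, and one of them, $q$, is not special. Swap the $\psi$-types of $p$ and $q$, and let $q$ replace $p$ in the tree. This preserves feasibility and the number of special cities. By the marking rule, it does not decrease the weight. Repeat until every tree city is marked. ∎

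*Proof of Proposition 8.* For every nonempty $U$, compute $\varphi$ and the marked cities. Try every choice of $|U|-1$ marked cities and their types that forms a spanning tree on $U$, and complete it optimally. There are $k^{O(k)}$ choices in total. Every completion is feasible, and by Lemma 10 the best one is optimal. Lemma 9 converts it to a longest tour. ∎

### The approximation scheme

Write $|\cdot|$ for the Euclidean norm. Translate and scale the input so that its centroid is $0$ and $\sum_p|p|=n$. The expected length of a random tour, together with convexity, gives

$$
\mathrm{OPT}\ge\frac1n\sum_{p,q}|p-q|\ge\sum_p|p|=n .
$$

Let $\eta=1/\lceil12d/\varepsilon\rceil$. For each point $p$, find by doubling the least $j\ge0$ with $|p|\le2^j$. Round $p$ to a nearest point $p'$ of the lattice $2^j\eta\,\mathbb Z^d$. Since $2^j\le1+2|p|$, this takes total time $O(n)$. The length of any tour changes by at most

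$$
2\sum_p|p-p'|\le3\eta\sqrt d\,n\le\varepsilon\,\mathrm{OPT}/4 .
$$

There are $O(\varepsilon^{-d}\log n)$ possible rounded locations, each described by $O(\log(n/\varepsilon))$ bits. Bucket the points by location.

Choose $k=O(\varepsilon^{-(d-1)/2})$ unit vectors such that every direction is within angle $\sqrt\varepsilon/2$ of one of them. Replace each by a rational vector $a_t$ within distance $\varepsilon/4$, of length at most $1$ and with $O(\log(1/\varepsilon))$ bits. The resulting polyhedral norm satisfies $(1-\varepsilon/2)|x|\le\|x\|\le|x|$.

Apply Proposition 8 to the rounded instance, and replace the visits to each location by its original points in arbitrary order. The resulting tour has length at least

$$
\big((1-\varepsilon/2)(1-\varepsilon/4)-\varepsilon/4\big)\mathrm{OPT}\ge(1-\varepsilon)\mathrm{OPT}.
$$

The running time is $O(n)+k^{O(k)}(\varepsilon^{-1}\log n)^{O(1)}$. The inequality $xy\le x^2+y^2$ separates off the power of $\log n$ and gives the bound in Theorem 3(b). ∎

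## 6. An exact algorithm: proof of Theorem 4

Let $P$ be a set of $n\ge4$ points in the plane, and let $T$ be a longest tour. Assume for now that no three points are collinear.

### A drawing with few crossings

The usual drawing of $T$ may have quadratically many crossings, so we use a different one. In the projective plane, draw each edge $pq$ as its *outer segment*: the closed arc of the line $pq$ that joins $p$ to $q$ through infinity. Say that two edges *conflict* if they have no common endpoint and their outer segments meet.

**Lemma 11.** Fewer than $2n$ pairs of edges of $T$ conflict. Every point of the projective plane lies on at most three outer segments of $T$.

*Proof.* Orient $T$, and let the edges $a\to b$ and $c\to d$ conflict. Their lines meet outside both ordinary segments, so the edges are opposite sides of a convex quadrilateral. The two diagonals have strictly greater total length than these two sides.

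If the diagonals were $ac$ and $bd$, exchanging the two edges for them would give a longer tour. So the diagonals are $ad$ and $cb$, and

$$
|a-d|+|c-b|>|a-b|+|c-d|. \tag{5}
$$

Now suppose four distinct edges $a_i\to b_i$, $i=1,\dots,4$, occur in this cyclic order, with the first conflicting with the third and the second with the fourth. Deleting them leaves directed paths $A_i$ from $b_i$ to $a_{i+1}$, with indices modulo $4$. Add the edges $a_1b_3$, $a_3b_1$, $a_2b_4$ and $a_4b_2$. The result is a single tour, traversing $A_1,A_4,A_3,A_2$ in that order. By (5) it is longer than $T$, a contradiction.

Thus the conflict graph has no crossing chords when its vertices are placed on a circle in tour order. It is therefore outerplanar, so it has fewer than $2n$ edges and contains no $K_4$.

A point of $P$ lies only on its own two outer segments. The outer segments through any other point conflict pairwise, so there are at most three of them. ∎

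### A small family of subproblems

Let $Q\supseteq P$ be the set of projective intersection points of lines spanned by $P$. From now on, an *arc* is a piece of a projective line between two points of $Q$. Let $\mathcal A$ be the arrangement of all lines spanned by $Q$. There are polynomially many arcs and cells. For each $p\in P$, fix a two-dimensional cell $c_p$ that has $p$ as a corner.

Let $B$ be a set of arcs. A black-and-white colouring of the cells *fits* $B$ if the colour changes across an edge of $\mathcal A$ exactly when that edge lies in an arc of $B$. At most two colourings fit $B$, and graph search finds them in polynomial time.

Let $C$ be a sufficiently large constant. Let $\mathcal F$ consist of all subsets of $P$ of size at most three, together with all sets $\{p: c_p\text{ is black}\}$ arising from a colouring that fits some $B$ with $|B|\le C\sqrt n$. This family does not depend on $T$, and it can be listed in time $n^{O(\sqrt n)}$.

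**Lemma 12.** The set $P$ can be split recursively into two nonempty parts, down to sets of size at most three, so that every set that occurs belongs to $\mathcal F$ and has at most $6C\sqrt n$ edges of $T$ leaving it.

*Proof.* Draw the outer segments of $T$, together with the three lines spanned by some three points of $P$. Take as vertices the points of $P$ and all crossings in this drawing. By Lemma 11 there are at most $6n$ vertices, all in $Q$.

The three lines cut the projective plane into four regions, each projectively equivalent to an ordinary triangle. In each region, extend the drawing to a straight-line triangulation without adding vertices. This gives $O(n)$ triangles. Their sides are arcs, and each triangle is a union of cells of $\mathcal A$.

The dual graph has maximum degree three. It embeds in the projective plane, so it has no $K_7$ minor. By [2], every $N$-vertex graph without a $K_7$ minor has a set of $O(\sqrt N)$ vertices whose removal leaves two mutually nonadjacent parts of size at most $2N/3$. Distributing the separator between the parts, we can split any $N\ge2$ triangles into two sets of size at most $2N/3$ that share $O(\sqrt N)$ sides.

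Do this recursively, down to single triangles. For a set $R$ of triangles that occurs, let $B(R)$ be the set of sides with exactly one incident triangle in $R$. Summing over the ancestors of $R$ gives

$$
|B(R)|\le\sum_{i\ge0}O\Big(\sqrt{(2/3)^i\,n}\Big)\le C\sqrt n .
$$

Colouring the cells inside $R$ black gives a colouring that fits $B(R)$. Hence the set $X(R)=\{p:c_p\text{ lies inside }R\}$ belongs to $\mathcal F$. Each $p$ is a corner of the triangle containing $c_p$, so a single triangle receives at most three points.

Let $pq$ be an edge of $T$ with $p\in X(R)$ and $q\notin X(R)$. Its outer segment is a path in the triangulation, from a corner of a triangle in $R$ to a corner of a triangle outside $R$. Consecutive vertices of this path share a triangle. So some vertex of the path touches triangles of both kinds, and is therefore an endpoint of a side in $B(R)$.

There are at most $2|B(R)|$ such endpoints, and each lies on at most three outer segments. Thus at most $6C\sqrt n$ tour edges leave $X(R)$. Discarding empty sets and trivial splits completes the proof. ∎

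### The dynamic program

A *path system* on $X$ is a set of vertex-disjoint paths covering $X$, with single points allowed as paths. Its *signature* is the set of its pairs of endpoints.

Process the sets $X\in\mathcal F\setminus\{P\}$ in order of size. For each signature with at most $3C\sqrt n$ pairs, store the longest path system found as follows. If $|X|\le3$, use brute force. Otherwise, try every combination of:

- a partition of $X$ into nonempty sets $X_1,X_2\in\mathcal F$;
- a stored system on $X_1$ and a stored system on $X_2$;
- a set of edges joining path ends in $X_1$ to path ends in $X_2$ that produces a path system.

For $X=P$, do the same but require the result to be a tour. Each step adds $O(\sqrt n)$ edges, so the total time is $n^{O(\sqrt n)}$.

Whether a combination is valid, and which signature it has, depend only on the two signatures and the added edges. For each set $X\ne P$ from Lemma 12, the induced system $T[X]$ has at most $3C\sqrt n$ paths. By induction, we store a system on $X$ with the signature of $T[X]$ and at least its length. At $X=P$ we therefore obtain a longest tour.

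### Degenerate inputs

Replace the $i$-th point $p_i$ by $p_i+\lambda(i,i^2)$. The orientation determinant of any three perturbed points has a nonzero $\lambda^2$ coefficient, so no three are collinear for small $\lambda>0$. Since there are finitely many tours, for small $\lambda$ every longest tour of the perturbed points is also longest for the original points.

The construction of $\mathcal F$ uses only signs of constant-degree polynomials in $\lambda$, so it can be carried out symbolically as $\lambda\to0^+$. Run the dynamic program on the resulting family of index sets, using the original distances. This proves Theorem 4. ∎
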